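# Nonuniqueness in the Lorentzian Calderón problem over simple manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct a simple Riemannian $n$-ball $(M,h)$ and a continuum of smooth, pairwise non-isometric Lorentzian metrics on $\mathbb R\times M$ with the same full Dirichlet-to-Neumann map. The metrics are time-periodic, conformal to $-dt^2+h$, and equal to it near the boundary. Thus every light ray enters and leaves through the boundary in bounded time and has no conjugate points. The earlier smooth full-data counterexamples hide a region that is causally cut off from the boundary. Our construction also disproves a unique continuation conjecture of Alexakis, Feizmohammadi and Oksanen.

## 1. Introduction

Let $(M,h)$ be a smooth compact connected Riemannian manifold of dimension $n\ge2$, with nonempty boundary and interior $M^\circ$. It is *nontrapping* if its geodesic segments have bounded length. It is *simple* if it is nontrapping, has no conjugate points, and has strictly convex boundary. Write $g_*=-dt^2+h$ and $\Box=-\partial_t^2+\Delta_h$.

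Let $g$ be a Lorentzian metric on $\mathbb R\times M$ for which $dt$ and the boundary are timelike. Its Dirichlet-to-Neumann map is
$$\Lambda_gf=\partial_\nu w|_{\mathbb R\times\partial M},\qquad \Box_gw=0,\quad w|_{\mathbb R\times\partial M}=f\in C_c^\infty,\quad w=0\text{ for }t\ll0 .$$
The Lorentzian Calderón problem asks whether $\Lambda_g$ determines $g$ up to isometry.

### Previous results

Uniqueness is known for product metrics (Belishev–Kurylev [4]) and, under a geometric control assumption, for time-analytic metrics (Eskin [7]). For smooth time dependence, Alexakis, Feizmohammadi and Oksanen treat a fixed conformal class under curvature bounds [1, 2]. Oksanen, Rakesh and Salo [14] prove uniqueness for compactly supported perturbations of the Minkowski metric when one of the two is small. Time-dependent potentials on product cylinders are recovered in [8] under convexity assumptions.

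The strongest negative result I know is due to Oksanen and Sarkkinen [15]. They give smooth counterexamples with full data by changing the metric in a region that cannot send signals to the boundary, or cannot receive signals from it. The examples in [12] use partial data. These results leave open whether uniqueness holds when the whole spacetime is causally accessible.

Unique continuation for waves can fail locally for smooth complex potentials (Alinhac–Baouendi [3]). Liao, Lü and Zhang [11] recently obtained real potentials. They also constructed waves in flat domains that vanish on a union of interior patches satisfying the geometric control condition. It was conjectured in [1, §1.2] that unique continuation from the whole boundary holds under a causal simplicity hypothesis, with no curvature bound.

### New results

**Theorem 1.** *Let $n\ge3$. There are a simple metric $h$ on the closed $n$-ball $M$ and smooth positive functions $c_s$, $0\le s\le1$, on $\mathbb R\times M$, periodic in $t$ and equal to $1$ near the boundary, such that the metrics*
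$$g_s=c_s\,(-dt^2+h)$$
*all have the same Dirichlet-to-Neumann map, and no two of them are isometric.*

*The same conclusion holds for:*

*(a) a nontrapping metric on a ball in $\mathbb R^n$, $n\ge3$, that is Euclidean near the boundary;*

*(b) a nontrapping domain in the round sphere $S^2$.*

Isometries here need not fix the boundary pointwise. In case (a), the $g_s$ extend to globally hyperbolic metrics on $\mathbb R^{1+n}$ that are Minkowski outside a cylinder.

Theorem 1 follows from a general criterion. Let $S\subset M^\circ$ be a nonempty, closed, two-sided embedded hypersurface. A *chord* is an injective unit-speed geodesic $\sigma:[0,\ell]\to M^\circ$ without conjugate points that meets $S$ transversally at both endpoints. It may also meet $S$ in between. We call $S$ a **shell** if every point of $S$ equals $\sigma(r)$ for some chord $\sigma$ and some $0<r<\ell$.

**Theorem 2.** *Suppose that $(M,h)$ is nontrapping and contains a shell $S$. Then there are $T>0$ and real functions $V,\phi,u\in C^\infty(\mathbb R\times M)$ such that:*

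1. *$\Box\phi=V\phi$ and $\Box u=Vu$;*
2. *$V$ and $\phi$ are $T$-periodic, and $u(t+T,x)=-u(t,x)$;*
3. *$\phi>0$ and $\operatorname{supp}u\supset\mathbb R\times S$;*
4. *$\phi=1$ and $u=V=0$ for $x$ in a collar of $\partial M$.*

We now state the conjecture of [1, §1.2]. Let $\mathscr E_p$ be the set of points not causally related to $p$. Their hypothesis (H1) asks for a proper surjective temporal function. Their (H3) asks that a null geodesic be the only causal path between any two of its points, and that $\exp_p$ map the spacelike vectors in its domain diffeomorphically onto $\mathscr E_p$. The conjecture says that, under (H1) and (H3), a solution of $\Box u=Vu$ with smooth $V$ vanishes on $\mathscr E_p$ if its Cauchy data vanish on the part of the boundary in $\mathscr E_p$.

**Corollary 3.** *This conjecture is false for every $n\ge3$, even for a product cylinder over a simple ball and a real potential.*

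The metrics $g_s$ differ at arbitrarily early times, and they all reduce to the same potential $V$. We therefore make no claim about the recovery of a potential, or about metrics known in the far past. Note also that a shell cannot coexist with a strictly convex function: consider a chord through a point where that function is maximal on $S$.

### Method and credits

Our construction has a resemblance to that of Liu and Wu [13]. They modulate a thin shell in time, with a profile reciprocal to a positive energy density of the incident wave. This cancels a known defect while keeping the material coefficients positive. Their defect is directional attenuation, cancelled to leading order. Ours is the leakage of a wave out of a shell, and a reciprocal modulation cancels it exactly (Section 5). Positivity is proved in Section 6. No theorem of [13] is used.

Several ideas are borrowed.

- Cascades of beams of increasing frequency go back to [3].
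- Our division formula is an instance of Gromov's algebraic solution of underdetermined equations [9, §2.3.8]. A repair with a sum-of-squares denominator that preserves the zero set is also used in [11].
- Daudé, Kamran and Nicoleau [6] turned a failure of unique continuation into a conformal factor, for Hölder Riemannian metrics and partial data.
- The proof of simplicity in Section 2 adapts Lam's thin-strip perturbation of the hemisphere [10], which gave a simple 5-ball with no strictly convex function. Lam also reports independent examples by Amar, Jia, and Petrunin–Korshunov.

## 2. Simple manifolds with a shell

**Lemma 4.** *Suppose that $M$ is nontrapping and that its geodesics are injective and have no conjugate points. Let $H\neq\emptyset$ be open, with $\overline H\subset M^\circ$. Suppose that each point of $\partial H$ lies on a geodesic segment in $M^\circ$ with both ends in $H$. Then $M$ contains a shell.*

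*Proof.* The interior points of geodesic segments in $M^\circ$ with both ends in $H$ form an open set $U\supset\overline H$. Choose a smooth compact domain $\Omega\subset U$ containing $\overline H$ in its interior, and put $S=\partial\Omega$.

Let $x\in S$. For a nonempty open set of unit vectors $\xi$, the geodesic $\exp_x(r\xi)$ reaches $H$ in both directions before leaving $M^\circ$. By nontrapping, it then meets $S$ again in both directions. The map $(r,\xi)\mapsto\exp_x(r\xi)$ is a local diffeomorphism for $r\ne0$. By Sard's theorem, these intersections are transversal for almost every $\xi$. ∎

**Lemma 5.** *Let $2\le d\le n$, regard $S^d$ as a great subsphere of $S^n$, and let $0<\ell\le1$. There are finitely many open, smooth, strictly convex domains $B_i\subset S^n$ with disjoint closures whose union meets every great-circle arc of length $\ell$ in $S^d$. Their closures contain no point orthogonal to $S^d$.*

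*Proof.* Take $\delta\ll\ell/d$ and a finite $\delta$-dense set $\{p_i\}\subset S^d$. Choose it generically, so that any $d$ differences $p_i-p_j$ formed from disjoint pairs are linearly independent. Put
$$O_i=\{x\in S^n:\ x\cdot p_i>x\cdot p_j\text{ for all }j\ne i\}.$$

Suppose that an arc of length $\ell$ in $S^d$ misses every $O_i$. Then each of its points has at least two nearest points among the $p_i$. Each subarc contains two points with a common nearest pair $p_i,p_j$, so $p_i-p_j$ is orthogonal to the 2-plane of the arc. Take $d$ subarcs at mutual distances greater than $2\delta$. They give $d$ independent vectors orthogonal to a 2-plane in $\mathbb R^{d+1}$, which is impossible.

Each $O_i$ is convex and lies in an open hemisphere. By central projection, it is exhausted by relatively compact, smooth, strictly convex domains. Compactness of the space of arcs finishes the proof. ∎

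**Proposition 6.** *For $n\ge3$, there is a simple metric on the closed $n$-ball that has a shell.*

*Proof.* **The metric.** Fix a smooth $\beta:\mathbb R\to[0,1]$ that equals $1$ outside $(1/4,3/4)$ and vanishes only at $1/2$. Put
$$\kappa^2=5\|\beta'\|_\infty+3,\qquad \ell=1/\kappa .$$
Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[\ell^2/100,\infty)$.

Apply Lemma 5 to the equator $S^{n-1}$ and arcs of length $\ell/8$. Choose a smooth $Q\ge0$ on the equator, supported in $\bigcup B_i$, whose integral over each such arc is at least $15/\ell$.

Use polar coordinates $(r,\theta)$ about the north pole. For small $\varepsilon>0$ put
$$r_1=\tfrac\pi2-4\varepsilon,\qquad \zeta=(r-r_1)/\varepsilon,\qquad M=\{r\le r_1+\varepsilon\}.$$
Define $h=dr^2+e^{2\gamma(r,\theta)}g_{S^{n-1}}$ by setting $\gamma=\log\sin r$ for $r\le r_1$ and
$$\gamma_r=\beta(\zeta)\cot r+\varepsilon\chi(\zeta)Q(\theta).$$
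Then $h$ is $O(\varepsilon)$-close to the round metric in $C^1$. The level sets of $r$ have shape operator $\gamma_r\,\mathrm{Id}$, so $\partial M$ is strictly convex. Along unit-speed geodesics,
$$\ddot r=\gamma_r(1-\dot r^2)\ge0. \tag{1}$$

Call $\{0\le\zeta\le1\}$ the strip. There $3\varepsilon\le\cot r\le5\varepsilon$. Both $\gamma$ and $\gamma_r$ are $O(\varepsilon)$, together with their $\theta$-derivatives. Since $\chi'Q\ge0$, we also have $-\gamma_{rr}\le5\|\beta'\|_\infty+2$. By the Gauss, Codazzi and Riccati equations, each sectional curvature in the strip is, up to $O(\varepsilon)$, a convex combination of $1$ and $-\gamma_{rr}$. It is therefore at most $\kappa^2$.

**Geodesics in the strip have length less than $\ell$.** Suppose that one has length $\ell$, and let $I$ be the middle half of its parameter interval. By (1), $\zeta$ is convex with values in $[0,1]$. Hence $|\dot\zeta|\le4/\ell$ on $I$, and $\int_I\ddot\zeta\le8/\ell$.

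In particular, $\dot r=O(\varepsilon)$ on $I$. So on $I$ the curve $\theta$ is $O(\varepsilon)$-close to a unit-speed great circle, and
$$\ddot\zeta\ge2\beta(\zeta)+\tfrac23\chi(\zeta)Q(\theta).$$
The part of $I$ where $\zeta\le\ell^2/100$ is an interval on which $\ddot\zeta\ge2$, so its length is at most $\ell/5$. Thus $\chi(\zeta)=1$ on a subinterval of $I$ of length $\ell/8$. This gives $8/\ell\ge10/\ell-O(\varepsilon)$, a contradiction for small $\varepsilon$.

By (1), a geodesic consists of at most one arc in the round cap $\{r<r_1\}$ and at most two arcs in the strip. Hence $M$ is nontrapping.

**There are no conjugate points.** Along a maximal geodesic, put $k=1$ in the cap and $k=\kappa^2$ in the strip. It suffices to find a positive $C^1$ solution of $\ddot y+ky=0$. Indeed, the index form of a nonzero normal field $Z$ vanishing at the ends of a subsegment is then at least
$$\int|\dot Z|^2-k|Z|^2=\int y^2\,|(Z/y)^{\cdot}|^2>0 .$$

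For a geodesic contained in the strip, take $y(t)=\cos\kappa t$. Otherwise take $y=\cos r$ in the cap and continue the solution into the strip. Suppose that the geodesic leaves the cap at $t=0$. On the remaining arc we have $t<\ell$ and, by (1), $\dot r(0)t\le\varepsilon$. Hence
$$y(t)\ge\sin(4\varepsilon)\cos\kappa t-\dot r(0)t\ge\sin(4\varepsilon)\cos1-\varepsilon>0 .$$
The incoming arc is treated in the same way. Thus $h$ is simple.

**The shell.** Fix $\varepsilon$ so small that each $\partial B_i\cap M$ is strictly convex for $h$, and that $Q(\theta)=0$ at all points of the strip outside $\bigcup B_i$. Simplicity is an open condition on the metric [16, Ch. 3]. We may therefore lower $\beta$ slightly near $1/2$, so that $\beta(1/2)<0$, while keeping simplicity and these two properties. Put
$$H=\{\zeta<1/2\}\setminus\bigcup\overline{B_i}.$$
This set contains the pole.

A point $x\in\partial H$ lies on at most one $\partial B_i$, and possibly on $\{\zeta=1/2\}$. In the latter case $\gamma_r(x)<0$. Since $n\ge3$, some unit vector at $x$ is tangent to each of these at most two hypersurfaces. For small nonzero times, its geodesic satisfies $\zeta<1/2$ and lies outside every $\overline{B_i}$. Lemma 4 now applies. ∎

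**Example (a).** Continue $\gamma$ beyond $\partial M$ with $\gamma_r>0$, so that $\gamma=\log r$ for $r\ge3$. The ball $\{r\le4\}$ is Euclidean near its boundary and contains the same shell. It is nontrapping because $\ddot r\ge c(1-\dot r^2)$ on the added annulus.

**Example (b).** Apply Lemma 5 with $d=n=2$ and $\ell=1$, and let $M=S^2\setminus\bigcup B_i$. Its geodesics have length less than $1$. Enlarge the $B_i$ slightly to strictly convex domains $B_i'$ with disjoint closures. Lemma 4 applies to $H=S^2\setminus\bigcup\overline{B_i'}$, using geodesics tangent to $\partial B_i'$.

## 3. A resonator on the shell

We now begin the proof of Theorem 2, so $M$ is any nontrapping manifold with a shell $S$.

The parameter $\lambda$ is large. Constants do not depend on $\lambda$, or on the parameters $\rho,\eta$ and the generation $k$ introduced below. The notation $O(\lambda^{-\infty})$ means $O(\lambda^{-N})$ for every $N$. A function on $\mathbb R\times M$ is "supported in $K$" if it is supported in $\mathbb R\times K$.

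### Families of chords

By transversality, the chords form a manifold $\mathcal C$, locally parametrized by $\dot\sigma(0)$. The map $(\sigma,r)\mapsto\dot\sigma(r)$ is a local diffeomorphism into the unit tangent bundle, also for $r$ slightly outside $[0,\ell]$.

Let $z$ be the signed distance to $S$, smooth on $\{|z|\le2\delta\}\subset M^\circ$. Since $S$ is a shell, after decreasing $\delta$ there is a compact family $\mathcal C_0$ of chords that covers $\{|z|\le\delta\}$.

Fix a complete Riemannian metric on $\mathcal C$. Let $\mathcal C_\eta$ be the closed $\eta$-neighbourhood of $\mathcal C_0$, and let $K_\eta\subset M^\circ$ be the union of its chords. These sets are compact. The inverse function theorem gives:

> (∗) If $\sigma\in\mathcal C_1$ and a unit vector is within a sufficiently small distance $d$ of $\dot\sigma(r)$, then it equals $\dot\sigma'(r')$ for a slightly extended chord $\sigma'$, with $\operatorname{dist}(\sigma,\sigma')+|r-r'|+|\ell-\ell'|\le Cd$.

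### An almost trapped wave

The following is a standard Bragg mirror; compare [5].

**Lemma 7.** *There are smooth real functions $\Phi>0$ and $F$ on $\mathbb R$ with*
$$-F''+(\Phi''/\Phi)F=F .$$
*Moreover, $\Phi$, $1/\Phi$ and their derivatives are bounded, $F(z)=\cos z$ near $0$, and $|F^{(j)}(z)|\le C_je^{-c|z|}$.*

*Proof.* Start with $\Phi=1-\varepsilon\beta$, where $0\le\beta\in C_c^\infty((0,1))$ is nonzero. Solve the equation with $(F,F')(0)=(1,0)$. Since $(F^2+F'^2)'=2(\Phi''/\Phi)FF'$, for small $\varepsilon>0$ we have
$$\vartheta^2:=(F^2+F'^2)(1)=1-4\varepsilon\int\beta(z)\sin2z\,dz+O(\varepsilon^2)<1 .$$
For $z\ge1$ the vector $(F,F')$ rotates, so it equals $(\vartheta,0)$ at some $L>1$.

Extend $\Phi|_{[0,L]}$ periodically to $[0,\infty)$, and then evenly to $\mathbb R$. The corresponding solution $F$ is even and satisfies $F(z+L)=\vartheta F(z)$ for $z\ge0$. ∎

On $\{|z|\le2\delta\}$, let $a>0$ solve $2\langle\nabla a,\nabla z\rangle+a\Delta z=0$ with $a|_S=1$. For every function $f$ of one variable,
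$$\Delta(af(z))=af''(z)+(\Delta a)f(z). \tag{2}$$

Take cutoffs $\chi_0(z)$ and $\chi_1(z)$ with values in $[0,1]$. Let $\chi_0$ equal $1$ near $0$ and be supported in $|z|<\delta$. Let $\chi_1$ equal $1$ for $|z|\le\delta$ and be supported in $|z|<2\delta$. Define
$$\phi_0=\chi_1a\,\Phi(\lambda z)+1-\chi_1,\qquad q_0=\Delta\phi_0/\phi_0,\qquad W=\chi_0a\,F(\lambda z).$$
By (2), $(-\Delta+q_0-\lambda^2)(aF(\lambda z))=0$ on $\{|z|\le\delta\}$. Consequently
$$C^{-1}\le\phi_0\le C,\qquad \|q_0\|_{C^j}\le C_j\lambda^{j+2},\qquad \|(-\Delta+q_0-\lambda^2)W\|_{C^j}=O(\lambda^{-\infty}). \tag{3}$$

For a small fixed $c_0>0$, the set $G=\{|z|\le c_0/\lambda\}\subset K_0$ satisfies
$$W\ge3/4,\qquad |\nabla W|\le\lambda/4\qquad\text{on }G. \tag{4}$$

### Avoiding resonance at even frequencies

Fix an integer $A\ge1$. It will be specified in Section 6 and depends only on $n$. For $0\le\mu\le\lambda^{-A}$ put
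$$q=q_0+\mu,\qquad P=\Box-q,\qquad \omega=\sqrt{\lambda^2+\mu},\qquad T=\pi/\omega .$$
From now on, *periodic* and *antiperiodic* mean $f(t+T)=f(t)$ and $f(t+T)=-f(t)$. Let $Y^l$ be the space of periodic functions $f=\sum_{j\in\mathbb Z}e^{2ij\omega t}f_j$ with
$$\|f\|_{Y^l}^2=\sum_j(1+|2j\omega|)^{2l}\|f_j\|_{L^2(M)}^2<\infty .$$

**Lemma 8.** *One can choose $\mu$ so that there is a linear operator $R$ on $Y^0$ with $PRf=f$ in $\mathbb R\times M^\circ$ and*
$$\|R\|_{Y^l\to Y^{l+1}}\le C\lambda^{A+2n+2}\qquad(l\ge0).$$
*If $f$ is independent of $t$, then so is $Rf$, and $\|Rf\|_{L^2}\le C\|f\|_{L^2}$.*

*Proof.* We need a right inverse of $P_\tau=\Delta+\tau^2-q$ for each $\tau=2j\omega$.

*Low frequencies.* Let $E_i$ be the Dirichlet eigenvalues of $-\Delta+q_0$. Its quadratic form is $\int\phi_0^2|\nabla(w/\phi_0)|^2$. By (3), min–max and Weyl's law, $E_i\ge ci^{2/n}$. In particular, the Dirichlet inverse of $P_0$ is uniformly bounded.

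We choose $\mu$ so that
$$|E_i+\mu-4j^2(\lambda^2+\mu)|\ge c_1\lambda^{-A-n}j^{-n}\qquad(i,j\ge1).$$
For fixed $j$, at most $C(j\lambda)^n$ indices $i$ can violate this. Each excludes an interval of values of $\mu$ of length $2c_1\lambda^{-A-n}j^{-n}/(4j^2-1)$. For small $c_1$, the total excluded length is less than $\lambda^{-A}$, so such a $\mu$ exists. For $|\tau|\le C_2\lambda^2$, the Dirichlet inverse of $P_\tau$ then has norm at most $C\lambda^{A+2n}$.

*High frequencies.* For large $|\tau|$, nontrapping gives
$$|\tau|\,\|w\|_{L^2}\le C\|(\Delta+\tau^2)w\|_{L^2},\qquad w\in C_c^\infty(M^\circ).$$
To see this, embed $M$ in a closed manifold. A normalized sequence violating the estimate would have a semiclassical measure that is a probability measure on the unit cosphere bundle, invariant under the geodesic flow [17, Ch. 5]. It would be supported over $M$, which is impossible.

Since $\|q\|_\infty\le C\lambda^2$, the same estimate holds for $P_\tau$ when $|\tau|\ge C_2\lambda^2$ and $C_2$ is large. By duality, $P_\tau$ then has a right inverse on $L^2(M)$ of norm at most $C/|\tau|$. ∎

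Fix this $\mu$. By (3), the antiperiodic function
$$v_0=W\cos\omega t$$
has an error $f_0=Pv_0$ that is supported in $K_0$ and is $O(\lambda^{-\infty})$ in every $C^j$ norm.

## 4. Beams along chords

Put $m=n+2$. At a point $p=(t,x)$, use normal coordinates $y$ on $M$ centred at $x$. Let $\mathcal J_jw(p)$ be the list of derivatives $\partial_t^i\partial_y^\alpha w(p)$ with $i\le1$ and $i+|\alpha|=j$. Write
$$\mathcal Jw=(\mathcal J_0w,\dots,\mathcal J_mw).$$
This is the jet of the Cauchy data of $w$. A change of orthonormal frame changes its norm by a bounded factor.

**Lemma 9.** *Let $\rho\ge\lambda$ and $0\le\eta\le1/2$. There are at most $\rho^C$ smooth real antiperiodic functions $w_i$ with the following properties.*

*(a) Each $w_i$ is supported in $K_{\eta+1/\rho}$, and $\|w_i\|_{C^j}\le C_j\rho^{C_j}$.*

*(b) We have $Pw_i=e_i+f_i$ with $e_i,f_i$ smooth and antiperiodic. Here $e_i$ is supported in $G$, $f_i$ is supported in $K_{\eta+1/\rho}$, and $\|f_i\|_{C^j}=O(\rho^{-\infty})$ for each $j$.*

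*(c) For every $p\in\mathbb R\times(K_\eta\setminus G)$ and every vector $\Xi$,*
$$\sum_i\langle\Xi,\mathcal Jw_i(p)\rangle^2\ge\rho^{-C}|\Xi|^2 .$$

*Proof.* Let $L=6m+6$, and let $\tau_0\in[\rho^L,2\rho^L]$ be an odd multiple of $\omega$. We use the frequencies $\tau=\nu\tau_0$ with $\nu\in\{1,3,\dots,2m+1\}$. Each $e^{-i\tau t}$ is antiperiodic.

**One beam.** Let $\sigma\in\mathcal C_1$ have length $\ell$. For a small fixed $r_0$, use geodesic polar coordinates $(r,\vartheta)$ about $\sigma(-r_0)$. Since $\sigma$ is injective and has no conjugate points, they form a chart near $\sigma$. By compactness, these charts have uniform size and bounds. The chord is $\{\vartheta=\vartheta_\sigma,\ r_0\le r\le r_0+\ell\}$.

With $\mathcal T=2\partial_r+\Delta r$, we have
$$P(e^{i\tau(r-t)}a)=e^{i\tau(r-t)}\big(i\tau\mathcal Ta+(\Delta-q)a\big)$$
for every time-independent amplitude $a$. Solve
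$$\mathcal Ta_0=0,\qquad \mathcal Ta_l=-(\Delta-q)a_{l-1}.$$
At $r=r_0$ prescribe $a_l=0$ for $l\ge1$, and $a_0=\chi(\rho^2(\vartheta-\vartheta_\sigma))$, where $\chi$ is a fixed bump function with $\chi(0)=1$. All the $a_l$ are supported in $|\vartheta-\vartheta_\sigma|\le C\rho^{-2}$. By (3) and induction,
$$\|a_l\|_{C^j}\le C_{jl}\,\rho^{2j+4l}.$$

Let $J$ be the largest integer at most $\rho$ such that $C_{jl}\le\rho$ for all $j,l\le J+2$. Then $J\to\infty$ as $\rho\to\infty$. Put
$$b=e^{i\tau(r-t)}\sum_{l=0}^J(i\tau)^{-l}a_l .$$
For $j\le J$, its amplitude is $a_0+O(\rho^{2j+5}/\tau)$ in $C^j$. Moreover,
$$Pb=e^{i\tau(r-t)}(i\tau)^{-J}(\Delta-q)a_J$$
has $C^j$ norm at most $C_j\rho^{C_j-2J}$. So $Pb=O(\rho^{-\infty})$ in each fixed $C^j$ norm.

Multiply $b$ by a cutoff in $r$ that equals $1$ on $[r_0,r_0+\ell]$ and falls to zero within distance $\rho^{-2}$. The commutator error is supported within $C\rho^{-2}$ of the endpoints of $\sigma$, and hence in $G$.

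By (∗), every point in the support of the resulting beam lies either in $G\subset K_0$ or on a chord within $C\rho^{-2}$ of $\sigma$. So if $\sigma\in\mathcal C_{\eta+C\rho^{-2}}$, the real and imaginary parts of the beam satisfy (a) and (b).

**Spanning at one point.** Let $x\in K_\eta\setminus G$, and let $\xi_0$ be the tangent at $x$ of a chord in $\mathcal C_\eta$. Parametrize the unit sphere in $T_xM$ stereographically by $\xi(\theta)$, $\theta\in\mathbb R^{n-1}$, with $\xi(0)=\xi_0$. Let $\Gamma$ be the set of directions corresponding to
$$\theta\in\rho^{-2}\{0,1,\dots,2m\}^{n-1}.$$
The point $x$ is at distance at least $c_0/\lambda$ from $S$. By (∗), each $\xi\in\Gamma$ is tangent, at an interior point, to a chord in $\mathcal C_{\eta+C\rho^{-2}}$. Take the beams along these chords, at all the frequencies $\nu\tau_0$.

Fix $t$, centre the coordinates at $(t,x)$, and dilate them by $\tau_0$. Divide each beam by the constant $a_0(x)e^{i\tau(r(x)-t)}$, whose modulus is comparable to $1$. Its $m$-jet then differs by $O(\rho^{2m+5}/\tau_0)=O(\rho^{-4m-1})$ from that of the plane wave $e^{i\nu(\xi\cdot y-t)}$.

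For these plane waves, at the origin,
$$\langle\Xi,\mathcal Je^{i\nu(\xi\cdot y-t)}\rangle=\sum_{j=0}^m(i\nu)^jp_j(\xi),\qquad p_j=A_j-B_j .$$
Here $A_j$ and $B_j$ are homogeneous polynomials of degrees $j$ and $j-1$, with $B_0=0$. Their coefficients are the entries of the $j$-th block $\Xi_j$.

If $p_j$ vanishes on the unit sphere, then $A_j=B_j=0$ by parity. Hence
$$\Xi_j\mapsto(1+|\theta|^2)^jp_j(\xi(\theta))$$
is an injective linear map into the polynomials of degree at most $2m$. Interpolation on the grid gives $\max_\Gamma|p_j|\ge c\rho^{-4m}|\Xi_j|$. Inverting the Vandermonde matrix in $\nu$ gives
$$\max_{\nu,\ \xi\in\Gamma}|\langle\Xi,\mathcal Je^{i\nu(\xi\cdot y-t)}\rangle|\ge c\rho^{-4m}|\Xi| .$$

The same bound therefore holds for the beams, with a smaller $c$. Undoing the dilation multiplies the $j$-th block by $\tau_0^j\ge1$, so the bound persists. Taking real and imaginary parts proves (c) at $(t,x)$, for every $t$.

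**Spanning everywhere.** By (a), this lower bound persists on a ball of radius $\rho^{-C}$ about $x$. Cover $K_\eta\setminus G$ by polynomially many such balls and collect their beams. ∎

## 5. Exact cancellation of the leakage

**Proposition 10.** *For large $\lambda$, there are smooth real functions $u$ and $V_1$, with $u$ antiperiodic and $V_1$ periodic, such that*
$$Pu=V_1u,\qquad \mathbb R\times S\subset\operatorname{supp}u\subset\mathbb R\times K_1 ,$$
*and $\|V_1\|_{C^j}=O(\lambda^{-\infty})$ for each $j$.*

We add successive generations of beams to $v_0$. Each generation makes a certain energy density positive wherever the previous generation has an error. We then divide the errors by this density.

### Step 1. The cascade

For $k\ge1$ put $\rho_k=2^k\lambda$. Let $\eta_0=0$ and $\eta_k=\eta_{k-1}+1/\rho_k$, so that $\eta_k\le1/\lambda$. Write $K^{(k)}=K_{\eta_k}$.

Let $w_{k,i},e_{k,i},f_{k,i}$ be given by Lemma 9 with $(\rho,\eta)=(\rho_k,\eta_{k-1})$. Put
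$$\mathcal E_{0,l}=\|f_0\|_{C^l},\qquad \mathcal E_{k,l}=\sum_i\|f_{k,i}\|_{C^l}.$$
There are increasing constants $N_l\ge l$, independent of $k$ and $\lambda$, such that
$$\mathcal E_{k-1,l}+\mathcal E_{k,l}\le N_l\,\rho_k^{-l^2-1}.$$
Let $l_k$ be the largest $l$ with $N_l\le\rho_k$, and put $\epsilon_k=\rho_k^{-l_k}$. Then $l_k\to\infty$ as $\rho_k\to\infty$, and
$$\mathcal E_{k-1,l_k}+\mathcal E_{k,l_k}\le\epsilon_k^{\,l_k}. \tag{5}$$

For coefficients $c_{k,i}\in[-1,1]$, define
$$v=v_0+\sum_{k\ge1}\epsilon_k\sum_ic_{k,i}w_{k,i}.$$
Since $\epsilon_k=O(\rho_k^{-\infty})$, this series converges in $C^\infty$. We have
$$Pv=e+\sum_{k\ge0}f_k,\qquad e=\sum_{k,i}\epsilon_kc_{k,i}e_{k,i},\qquad f_k=\epsilon_k\sum_ic_{k,i}f_{k,i}\quad(k\ge1).$$
Here $e$ is supported in $G$ and $f_k$ in $K^{(k)}$. Uniformly in the coefficients,
$$\|v-v_0\|_{C^j}+\|e\|_{C^j}=O(\lambda^{-\infty}),\qquad \|v\|_{C^j}\le C_j\lambda^j. \tag{6}$$

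### Step 2. A positive energy density

Let $X=-(\partial_tv)\partial_t+\nabla_hv$ be the Lorentzian gradient of $v$, and put
$$D=\sum_{j=0}^m(X^jv)^2 .$$

**Lemma 11.** *For large $\lambda$, the coefficients can be chosen so that $D\ge1/10$ on $\mathbb R\times G$ and*
$$D\ge\epsilon_k^{\,C_*}\quad\text{on }\mathbb R\times K^{(k-1)}\qquad\text{for every }k\ge1 .$$
*The constant $C_*$ is independent of $k$ and $\lambda$.*

*Proof.* On $G$ we use (4). If $|\cos\omega t|\ge1/2$, then $|v_0|\ge3/8$. Otherwise $(\partial_tv_0)^2-|\nabla v_0|^2\ge\lambda^2/4$. By (6), $v^2+(Xv)^2\ge1/10$ on $\mathbb R\times G$, for every choice of coefficients.

Now choose the $c_{k,i}$ independently and uniformly in $[-1,1]$. Fix $k$, write $\epsilon=\epsilon_k$, and condition on all the other generations. For large $\lambda$, any fixed power of $\rho_k$ is at most $\epsilon^{-1}$, uniformly in $k$. By antiperiodicity, it suffices to work on
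$$\Sigma=[0,T]\times(K^{(k-1)}\setminus G).$$

*The distribution of the jet.* Fix $p\in\Sigma$ and let $Z=(Z_0,\dots,Z_m)=\mathcal Jv(p)$. Then $|Z|\le\epsilon^{-1}$. By Lemma 9(c) and the Cauchy–Binet formula, the matrix with columns $\mathcal Jw_{k,i}(p)$ has a maximal minor of modulus at least $\rho_k^{-C}$. Conditioning on the coefficients outside this minor shows that $Z$ has a density bounded by $\epsilon^{-C}$.

Since $(Z_0,Z_1)=(v,dv)(p)$ has $n+2$ components,
$$\mathbb P\big(|v(p)|+|dv(p)|\le3r\big)\le\epsilon^{-C}r^{n+2}. \tag{7}$$
Norms are taken in the metric $dt^2+h$.

*A triangular structure.* Let $v^{[j]}$ be the homogeneous Taylor polynomial of $v$ of degree $j$ at $p$. Let $H_j[Z_j]$ be the homogeneous polynomial solution of the flat wave equation with Cauchy data $Z_j$.

Near $p$, the function $Pv$ is the sum of $f_k$ and a function fixed by the conditioning. The degree $j-2$ Taylor part of $Pv$ is $(-\partial_t^2+\Delta_y)v^{[j]}$, plus a linear expression in $v^{[0]},\dots,v^{[j-1]}$ with coefficients polynomially bounded in $\lambda$. By (5) and induction on $j\le m$,
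$$v^{[j]}=H_j[Z_j]+(\text{a fixed affine function of }Z_0,\dots,Z_{j-1})+O(\epsilon^{l_k-C}).$$

Repeatedly differentiate $Xv=g_*^{-1}(dv,dv)$ along $X$. For $j\ge2$, this shows that $X^jv(p)$ equals $2\,j!\,v^{[j]}(X(p))$ plus a polynomial in derivatives of $v$ of order less than $j$. Therefore
$$X^jv(p)=2\,j!\,H_j[Z_j](X(p))+Q_j(Z_0,\dots,Z_{j-1})+O(\epsilon^{l_k-C}) \tag{8}$$
for $2\le j\le m$, with polynomials $Q_j$ fixed by the conditioning.

The vector $X(p)$ is determined by $Z_1$ and has the same norm. The linear functional $Z_j\mapsto H_j[Z_j](X(p))$ has norm at least $c|Z_1|^j$. To see this, test it on $(\xi\cdot y-t)^j$, with the unit vector $\xi$ chosen so that $|\xi\cdot X_y-X_t|=|X_y|+|X_t|$.

Let $r$ and $d$ be fixed positive powers of $\epsilon$. For large $\lambda$, the error in (8) is at most $d$. Given $Z_0,\dots,Z_{j-1}$ with $|Z_1|\ge r$, the condition $|X^jv(p)|\le2d$ then confines $Z_j$ to a slab of width $Cdr^{-j}$. Integrate successively in $Z_m,\dots,Z_0$. Each of the $m$ indices $j=0,2,3,\dots,m$ contributes a factor $d$, so
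$$\mathbb P\big(|dv(p)|\ge r,\ |X^jv(p)|\le2d\text{ for }0\le j\le m\big)\le\epsilon^{-C}r^{-C}d^{\,n+2}. \tag{9}$$
The exponents $C$ do not depend on $r$ or $d$.

*Two union bounds.* By (6), the functions $|v|+|dv|$ and $X^jv$, $j\le m$, have Lipschitz constants at most $\epsilon^{-1}$.

Apply (7) on an $\epsilon r$-dense subset of $\Sigma$ with at most $C(\epsilon r)^{-n-1}$ points. Outside an event of probability $\epsilon^{-C}r$, we obtain $|v|+|dv|\ge2r$ on all of $\Sigma$. Fix $r$, a power of $\epsilon$, so that this probability is at most $\epsilon$.

Next apply (9) on an $\epsilon d$-dense subset with at most $C(\epsilon d)^{-n-1}$ points. Outside an event of probability $\epsilon^{-C}r^{-C}d$, the event in (9) occurs at none of these points. Fix $d\le r/2$, a power of $\epsilon$, so that this probability is also at most $\epsilon$.

Outside these two events, $D\ge d^2$ on $\Sigma$. Otherwise a point of the second subset would satisfy $|X^jv|\le2d\le r$ for all $j\le m$. It would then have $|dv|\ge r$, which we have excluded.

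Finally, $\sum_k2\epsilon_k<1$ for large $\lambda$. So one choice of coefficients works for all $k$. ∎

### Step 3. The reciprocal modulation

Fix coefficients as in Lemma 11. Let $f$ be smooth and antiperiodic, with $D\ge d$ on its support for some $0<d\le1$. Define
$$\alpha_j=\frac{f\,X^jv}{D},\qquad\text{so that}\qquad f=\sum_{j=0}^m\alpha_jX^jv .$$
Put
$$b[f]=\sum_{j=1}^m\sum_{i=0}^{j-1}(-1)^i(X^i\alpha_j)(X^{j-1-i}v),\qquad c[f]=\sum_{j=0}^m(-1)^jX^j\alpha_j .$$
The sum obtained by applying $X$ to $b[f]$ telescopes, and gives
$$f=Xb[f]+c[f]\,v. \tag{10}$$

Under translation by $T$, each of $v$, $f$ and $X$ changes sign. So $D$ is unchanged and $\alpha_j$ is multiplied by $(-1)^j$. It follows that $b[f]$ and $c[f]$ are periodic. By (6),
$$\|b[f]\|_{C^j}+\|c[f]\|_{C^j}\le C_j(\lambda/d)^{C_j}\|f\|_{C^{j+m}}. \tag{11}$$

Apply this to $e$ with $d=1/10$, and to $f_{k-1}$ with $d=\epsilon_k^{C_*}$. For $e$, the bound (11) is $O(\lambda^{-\infty})$. For $f_{k-1}$, by (5), it is at most $C_j\epsilon_k^{\,l_k-C_j'}$ whenever $l_k\ge j+m$.

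For fixed $\lambda$ and $j$, we have $l_k\to\infty$ as $k\to\infty$. Hence the series
$$b=b[e]+\sum_{k\ge0}b[f_k],\qquad c=c[e]+\sum_{k\ge0}c[f_k]$$
converge in $C^\infty$. Also $\min_kl_k\to\infty$ as $\lambda\to\infty$, so both sums are $O(\lambda^{-\infty})$ in each fixed $C^j$ norm. By (10), $Pv=Xb+cv$.

Now put
$$u=e^{-b/2}v,\qquad V_1=c-\tfrac12\Box b+\tfrac14g_*^{-1}(db,db).$$
Then
$$Pu=e^{-b/2}\Big(Pv-Xb+\big(-\tfrac12\Box b+\tfrac14g_*^{-1}(db,db)\big)v\Big)=V_1u .$$
The function $u$ has the same support as $v$. This support lies in $\mathbb R\times K_1$, and it contains $\mathbb R\times S$ because $D>0$ there. This proves Proposition 10. ∎

## 6. Proofs of the main results

### Proof of Theorem 2

We look for a periodic solution $\phi_0+\psi$ of $(P-V_1)(\phi_0+\psi)=0$. Since $P\phi_0=-\mu\phi_0$, it suffices to solve
$$\psi=R(\mu\phi_0)+R(V_1\phi_0)+R(V_1\psi). \tag{12}$$

By Lemma 8 and Proposition 10, the operator $RV_1$ has norm $O(\lambda^{-\infty})$ on $Y^{2n+1}$. The function $\phi_0$ is independent of $t$, so $\|R(\mu\phi_0)\|_{Y^{2n+1}}\le C\lambda^{-A}$. A Neumann series therefore solves (12), with
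$$\|\psi\|_{Y^{2n+1}}\le C\lambda^{-A}.$$
Since $R$ gains one time derivative and $V_1$ is smooth, (12) gives $\psi\in Y^l$ for every $l$.

In $\mathbb R\times M^\circ$ we have
$$\Delta\psi=\partial_t^2\psi+(q+V_1)\psi+(\mu+V_1)\phi_0 .$$
The coefficients are real, so we may replace $\psi$ by its real part. Interior elliptic estimates for $\Delta$ exchange two time derivatives for two space derivatives. Thus $\psi$ is smooth in the interior.

Fix $\chi\in C_c^\infty(M^\circ;[0,1])$ equal to $1$ near $K_1$. Apply the elliptic estimate $n$ times, using $\|q+V_1\|_{C^j}\le C_j\lambda^{j+2}$. This bounds $\chi\psi$ in $H^1_tH^{2n}_x$, with normalized measure in $t$. Sobolev embedding gives
$$\|\chi\psi\|_{L^\infty}\le C\lambda^{B-A},$$
where the exponent $B$ depends only on $n$. We take $A=B+1$.

For large $\lambda$, the function $\phi=\phi_0+\chi\psi$ is then positive, by (3). It is periodic and equals $1$ near the boundary. Define $V=\Box\phi/\phi$. Near $\mathbb R\times K_1$ we have $V=q+V_1$. Since $u$ is supported there, $\Box u=Vu$ everywhere. ∎

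### Proof of Theorem 1

Take $(M,h)$ from Proposition 6, or from Example (a) or (b), and apply Theorem 2. Multiply $u$ by a small constant so that $|u|<\phi$. For $|s|\le1$ put
$$\phi_s=\phi+su,\qquad g_s=\phi_s^{4/(n-1)}g_* .$$

**The boundary data agree.** Since $\Box\phi_s=V\phi_s$,
$$\Box_{g_s}w=\phi_s^{-\frac{2(n+1)}{n-1}}\operatorname{div}_{g_*}(\phi_s^2\operatorname{grad}_{g_*}w)=\phi_s^{-\frac{n+3}{n-1}}(\Box-V)(\phi_sw).$$
So multiplication by $\phi_s/\phi_{s'}$ maps solutions for $g_s$ bijectively to solutions for $g_{s'}$. It preserves supports, and it is the identity near the boundary, where both metrics equal $g_*$. Hence $\Lambda_{g_s}=\Lambda_{g_{s'}}$.

**The metrics are not isometric.** Consider the volume per unit time,
$$\mathcal V(s)=\frac1{2T}\int_0^{2T}\!\!\int_M(\phi+su)^{\frac{2(n+1)}{n-1}}\,d\mathrm{vol}_h\,dt .$$
It is strictly convex in $s$, because $u\not\equiv0$. It is even, as translation by $T$ shows. So it is strictly increasing on $[0,1]$.

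For two points $p,p'$, let $I(p,p')$ be the union of the causal curves joining them. This set does not depend on $s$. Let $\Theta$ be the absolute difference of their time coordinates. Then $I(p,p')$ lies in a time slab of height $\Theta$. If $\Theta>2\operatorname{diam}M$, it also contains a slab of height $\Theta-2\operatorname{diam}M$. Therefore, uniformly in $p$ and $p'$,
$$\operatorname{Vol}_{g_s}I(p,p')=\mathcal V(s)\,\Theta+O(1),$$
$$\operatorname{Area}_{g_s}\big(I(p,p')\cap(\mathbb R\times\partial M)\big)=|\partial M|\,\Theta+O(1).$$

An isometry maps sets $I(p,p')$ to sets of the same kind and preserves both quantities. Letting the volume tend to infinity shows that it preserves $\mathcal V(s)/|\partial M|$. Hence the metrics $g_s$, $0\le s\le1$, are pairwise non-isometric. ∎

### Proof of Corollary 3

Take the simple ball of Proposition 6 and the metric $g_*$. The function $t$ gives (H1). On a simple manifold, each exponential map is a diffeomorphism onto $M$, and each geodesic is the unique shortest path between its endpoints [16, Ch. 3]. This gives (H3), with
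$$\mathscr E_{(t_0,x_0)}=\{(t,x):|t-t_0|<d_h(x,x_0)\}.$$

The function $u$ of Theorem 2 has zero Cauchy data on the entire boundary. But every $\mathscr E_p$ is open and meets $\mathbb R\times S\subset\operatorname{supp}u$. So $u$ does not vanish identically on any $\mathscr E_p$. ∎

## References

1. S. Alexakis, A. Feizmohammadi, L. Oksanen, *Lorentzian Calderón problem under curvature bounds*, Invent. Math. 229 (2022), 87–138. Numbering follows arXiv:2008.07508.
2. S. Alexakis, A. Feizmohammadi, L. Oksanen, *Lorentzian Calderón problem near the Minkowski geometry*, J. Eur. Math. Soc. 27 (2025), 3771–3792.
3. S. Alinhac, M. S. Baouendi, *A non uniqueness result for operators of principal type*, Math. Z. 220 (1995), 561–568.
4. M. Belishev, Y. Kurylev, *To the reconstruction of a Riemannian manifold via its spectral data (BC-method)*, Comm. Partial Differential Equations 17 (1992), 767–804.
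5. C. Castro, E. Zuazua, *Concentration and lack of observability of waves in highly heterogeneous media*, Arch. Ration. Mech. Anal. 164 (2002), 39–72.
6. T. Daudé, N. Kamran, F. Nicoleau, *On nonuniqueness for the anisotropic Calderón problem with partial data*, Forum Math. Sigma 8 (2020), e7.
7. G. Eskin, *Inverse problems for general second order hyperbolic equations with time-dependent coefficients*, Bull. Math. Sci. 7 (2017), 247–307.
8. A. Feizmohammadi, J. Ilmavirta, Y. Kian, L. Oksanen, *Recovery of time-dependent coefficients from boundary data for hyperbolic equations*, J. Spectr. Theory 11 (2021), 1107–1143.
9. M. Gromov, *Partial Differential Relations*, Springer, 1986.
10. K. Lam, *Simple manifolds need not admit strictly convex foliations*, arXiv:2611.39358.
11. Z. Liao, Q. Lü, X. Zhang, *Observability of wave equations with time- and space-dependent potentials: a counterexample under GCC and a positive criterion on the disk*, arXiv:2610.25327.
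12. T. Liimatainen, L. Oksanen, *Counterexamples to inverse problems for the wave equation*, Inverse Probl. Imaging 16 (2022), 467–479.
13. H. Liu, W. Wu, *Time-modulated refocusing in inhomogeneous medium*, arXiv preprint, August 2026.
14. L. Oksanen, Rakesh, M. Salo, *Semiglobal uniqueness for the Lorentzian Calderón problem*, arXiv:2608.13116.
15. L. Oksanen, M. Sarkkinen, *Counterexamples to the Lorentzian Calderón problem*, arXiv:2604.20320.
16. G. Paternain, M. Salo, G. Uhlmann, *Geometric Inverse Problems*, Cambridge University Press, 2023.
17. M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
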